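\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Filamentation thresholds for the Rankine vortex]
{Filamentation thresholds for the Rankine vortex of 2-D incompressible Euler equations}
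\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniformly small waves on the boundary of a circular vortex patch can filament for all time. The patch $r^2<1+\delta\cos m\theta$, with $\delta$ small, has linearly growing perimeter once the steepness $m\delta$ exceeds an absolute constant. Without any smallness, every smooth simply connected $m$-fold patch whose angular impulse exceeds that of the disc by $C/m$ has linearly growing total curvature, if $m$ is large. We also find the exact energy threshold near the disc. A simply connected patch with at least the energy of the nearly circular Kirchhoff ellipse of the same area and impulse is that ellipse, or has linearly growing perimeter. The same holds for Kelvin waves in each symmetry class. The proof combines a localization of the Biot--Savart law, taken from the work of Shao, Wei and Zhang on spiral vortex sheets, with a topological rule for transporting winding numbers.
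\end{abstract}

\maketitle

\section{Introduction}

We study the 2-D incompressible Euler equations in vorticity form,
\begin{equation}\label{Euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \psi=\frac1{2\pi}\ln|\cdot|*\omega,
\end{equation}
for $(t,x)\in[0,\infty)\times\R^2$. A vortex patch is a solution $\omega(t)=\one_{D_t}$. It is global and unique by Yudovich's theorem \cite{Yu}. If $\pa D_0$ is smooth, then $\pa D_t$ stays smooth and $u$ is Lipschitz in $x$, locally uniformly in $t$ \cite{Ch,BC}. The unit disc $\D$ gives a steady patch, the Rankine vortex, which is stable in $L^1$ \cite{WP,SV}.

Stability in $L^1$ gives no control of the boundary, and two kinds of behavior occur near the disc. Some waves persist. The Kirchhoff ellipses and the $m$-fold Kelvin waves \cite{Bu,HMV} rotate rigidly, and there are quasi-periodic patches near ellipses \cite{BHM}. In computations, other waves overturn and shed filaments that keep lengthening \cite{DZ,Pu,Dr}. This leads to two questions. \emph{Can a uniformly small perturbation of the circle filament for all time? Where is the threshold beyond which a nearly circular patch must do so?}

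Choi and Jeong proved perimeter growth on long finite time intervals for $L^1$-small perturbations of the disc \cite{CJ1} and of Kelvin waves \cite{CJ2}. Elgindi and Jeong \cite{EJ2} obtained spiral formation for patches with a corner. The first smooth planar patches with unbounded perimeter are due to Drivas, Elgindi and Jeong \cite{DEJ}. Their examples are not simply connected. Brownfield \cite{Br} then gave a simply connected example. His argument uses $m$-fold symmetry, energy close to that of the disc, and large angular impulse. The last requirement excludes patches lying in a thin neighborhood of the disc. To our knowledge, both questions above have remained open.

\subsection{Main results}
We call a bounded domain $D$ \emph{admissible} if $\pa D$ is a $C^\infty$ Jordan curve, $|D|=\pi$ and $\int_Dx\dd x=0$. The last two conditions are normalizations. We call $D$ \emph{$m$-fold} if it is invariant under the rotation by $2\pi/m$. The flow preserves these properties. It also conserves the excess impulse and the energy,
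\[
I(D):=\frac12\int_D|x|^2\dd x-\frac\pi4,\qquad
E(D):=-\frac1{4\pi}\int_D\int_D\ln|x-y|\dd x\dd y .
\]
If $D\ne\D$, then $I(D)>0$, and we define the conserved ratio
\[
\kappa(D):=\frac12-\frac{E(\D)-E(D)}{I(D)} .
\]
We write $|\pa D|$ for the perimeter and $\cK(D)\ge2\pi$ for the total absolute curvature of $\pa D$.

\begin{theorem}\label{Thm1}
There are absolute constants $C_*,c_*>0$ with the following property. Let $m\ge3$, let $D_0\neq\D$ be admissible and $m$-fold, and put $I=I(D_0)$, $\kappa=\kappa(D_0)$. Assume that $m\kappa\ge C_*$.
\begin{enumerate}[\rm(i)]
\item For all $t\ge1$, we have $\cK(D_t)\ge c_*m\kappa\,t-3\cK(D_0)$.
\item If in addition $I\ln(\e+1/I)\le\kappa/C_*$, then for all $t\geq1$,
\[
|\pa D_t|\ge c_*m\kappa\,t-\cK(D_0).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cor}
Let $f\not\equiv0$ be smooth and $2\pi$-periodic with mean zero. There is $C_f>1$ such that, if $C_f/m\le\delta\le1/C_f$, the patch starting from
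\[
D_0=\big\{r\e^{\ii\theta}:\ r^2<1+\delta f(m\theta)\big\}
\]
satisfies $|\pa D_t|\ge m\delta\,t/C_f-\cK(D_0)$ for all $t\ge1$.
\end{corollary}

We add some comments.
\begin{enumerate}[1.]
\item Take $f=\cos$ and $\delta=C_f/m$, and let $m\to\infty$. The initial boundaries are analytic polar graphs with uniformly bounded slope, and they converge to the circle in $C^\alpha$ for every $\alpha<1$. Their perimeters grow at a rate bounded below independently of $m$. This answers the first question.
\item We always have $\kappa\gtrsim\min\{I,1\}$; see \eqref{kappa-low}. For large $m$, part (i) therefore applies to \emph{every} admissible $m$-fold patch with $I\ge C/m$, whatever its energy. In particular, rigidly rotating and time-periodic admissible $m$-fold patches have $I\le C/m$. This is a time-dependent counterpart of Park's estimates for rotating patches \cite{Pa}.
\item The order $1/m$ of the threshold for $\kappa$ is optimal, since small Kelvin waves have $\kappa\to1/(2m)$; see Remark \ref{Rem}.
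\item Dritschel's computations \cite{Dr} suggest that waves of small steepness can also filament. We prove nothing about $C^1$-small perturbations.
\end{enumerate}

For fixed $m$ and small impulse, the threshold can be found exactly. We recall the Kelvin waves of Burbea \cite{Bu} and Hmidi, Mateu and Verdera \cite{HMV}, rescaled to have area $\pi$. For each $m\ge2$ there is a continuous family of admissible $m$-fold domains $V_a=\{r^2<\sigma_a(\theta)\}$, defined for small $a>0$, with $\sigma_a$ even. The patch $V_a$ rotates rigidly with angular velocity $\lambda_a$. Equivalently, its stream function minus $\lambda_a|x|^2/2$ is constant on $\pa V_a$. As $a\to0$,
\begin{equation}\label{Kelvin}
\sigma_a(\theta)=1+2a\cos m\theta+o(a)\ \text{ uniformly in }\theta,\qquad \lambda_a\to\frac{m-1}{2m}.
\end{equation}
For $m=2$ these are the Kirchhoff ellipses. The impulse $I(V_a)=\frac\pi2a^2+o(a^2)$ takes all small positive values.

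\begin{theorem}\label{Thm2}
For each $m\ge2$ there are $a_m,c_m>0$ with the following property. Let $0<a<a_m$, and let $D_0$ be admissible with
\[
I(D_0)=I(V_a),\qquad E(D_0)\ge E(V_a).
\]
If $m\ge3$, assume that $D_0$ is $m$-fold. If $m=2$, no symmetry is assumed. Then either $D_0$ is a rotation of $V_a$, or
\[
|\pa D_t|\ge c_mt-C\cK(D_0)\qquad\forall\ t\ge0,
\]
where $C$ is an absolute constant.
\end{theorem}

We comment on this result as well.
\begin{enumerate}[1.]
\item The classical formula for the energy of an ellipse makes the case $m=2$ explicit. Every admissible patch with small $I>0$ and
\[
E\ge\frac\pi{16}-\frac\pi8\ln\Big(1+\frac{2I}\pi\Big)
\]
is an ellipse or has linearly growing perimeter. The strict inequality holds on a nonempty open set of data; see Remark \ref{Rem}.
\item The threshold is attained by $V_a$, whose perimeter is constant. The growth rate $c_m$ does not degenerate as the energy approaches the threshold.
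\item Wan \cite{Wa}, Tang \cite{Ta}, and Choi and Jeong \cite{CJ2} obtained stability of these rotating patches from their local maximality for the energy, under a restriction on the support. Proposition \ref{Prop.max} below is a version of that maximality in which the competitor is not assumed close to $V_a$ relative to $a$. Theorem \ref{Thm2} describes the patches of larger energy, which exist once the restriction is removed.
\end{enumerate}

\subsection{Difficulties and key ideas}
Our starting point is the idea by which Shao, Wei and Zhang \cite{SWZ} constructed algebraic spiral vortex sheets. Under $m$-fold symmetry the Cauchy kernel becomes $(1-(y/x)^m)^{-1}$. They expand it in a geometric series. The constant term gives a local model, in which each circle rotates at the rate set by the circulation it encloses. The other terms are a perturbation when $m$ is large. High symmetry was used earlier by Elling \cite{El}, and related velocity bounds appear in \cite{EJ1,Pa}. We apply this splitting to the time-dependent problem. The remainder is $O(1/m)$, both in the velocity and in the energy, however complicated the patch becomes.

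The first difficulty is that such an error can carry a particle across the whole patch, given enough time. No fixed boundary particle is known to stay far out and rotate slowly. We follow instead whichever boundary point is outermost at the moment. This point jumps, but a planarity argument shows that its winding number changes as the local model predicts, up to $O(1/m)$ per unit time. The same argument attaches to every interior particle a boundary point with nearly the same winding number. Ordering boundary points by access paths is an old device from the theory of twist maps and prime ends. The use of differential winding for perimeter growth is in \cite{CJ1,DEJ,Br}.

The second difficulty is to keep the rotation rates apart for all time. Here we use the quotient $\kappa$ of the pseudo-energy by the excess impulse. The nonradial modes contribute only $O(1/m)$ to it. The rest must come from a lag in the angular velocity.

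In Theorem \ref{Thm2} the small parameter is $I$ in place of $1/m$. Without symmetry the origin may leave the patch, so we measure winding around every particle of the patch and average. The errors are controlled by a maximal function along trajectories, as in Crippa and De Lellis \cite{CDL}.

\subsection{Notations and conventions}
\begin{itemize}
\item We identify $\R^2$ with $\C$, and write $x=r\e^{\ii\theta}$ and $\sigma=r^2$. Thus $\mathrm dx=\frac12\mathrm d\sigma\dd\theta$. The open disc of radius $r$ about $0$ is $B_r$, and $\Arg$ is the principal argument.
\item $X_t$ is the flow of $u$. It is bi-Lipschitz and preserves area. A \emph{particle} is a trajectory $x(t)=X_t(x_0)$.
\item $r_-(t)$ and $r_+(t)$ are the minimum and maximum of $|x|$ on $\pa D_t$. Points attaining them are called \emph{innermost} and \emph{outermost}. Note that $r_+\ge1$.
\item $\psi_D$ is the stream function of $\one_D$, and
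\[
Q(g):=-\frac1{4\pi}\iint\ln|x-y|\,g(x)g(y)\dd x\dd y .
\]
If $\int g=0$, then $Q(g)$ is the kinetic energy of the flow with vorticity $g$, so $Q(g)\ge0$.
\item The constants $C,c$, and those in $\lesssim$ and $O(\cdot)$, are absolute.
\end{itemize}

\section{A road map of the proof}

This section states four propositions and deduces the main results from them.

\subsection{The twist of the boundary}
Let $F:\D\to D_0$ be a Riemann map and put $Z(t,s):=X_t(F(\e^{\ii s}))$. This is a positively oriented Lipschitz parametrization of $\pa D_t$. The set $\{(t,s,y):t\ge0,\ s\in\R,\ y\in D_t\}$ is simply connected. Fix on it a continuous determination $\vartheta(t,s;y)$ of $\arg(Z(t,s)-y)$. We define the \emph{twist} by
\[
d(t,s;y):=\vartheta(t,s;y)-s .
\]
It is periodic in $s$ with period $p=2\pi$.

Suppose that $D_0$ is $m$-fold with $m\ge2$. Then $0\in\overline{D_0}$ by Brouwer's theorem. Also $0\notin\pa D_0$, because the rotation cannot fix an inner normal. We then choose $F(0)=0$, so that
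\[
X_t(0)=0,\qquad Z(t,s+2\pi/m)=\e^{2\pi\ii/m}Z(t,s).
\]
When we take $y=0$ for such a patch, we speak of the \emph{symmetric setting}. In it we write $d(t,s):=d(t,s;0)$ and use the smaller period $p=2\pi/m$.

In both settings,
\begin{equation}\label{osc}
\begin{gathered}
\osc_s d(t,s;y)\le p+\frac p{2\pi}\oint_{\pa D_t}|\mathrm d\arg(z-y)|,\\
\oint_{\pa D_t}|\mathrm d\arg(z-y)|\le\cK(D_t).
\end{gathered}
\end{equation}
The first inequality follows by integrating over one period. For the second, let $L_\alpha$ be the line through $y$ with direction $\alpha\in[0,\pi)$. The left side is the integral in $\alpha$ of the number of points of $\pa D_t\cap L_\alpha$. The right side is the integral of the number of points where the tangent is parallel to $L_\alpha$. By Rolle's theorem, the second number is at least the first.

\subsection{The local model}
The angular velocity of the local model is
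\[
\Omega(t,r):=\frac{|D_t\cap B_r|}{2\pi r^2}\le\min\Big\{\frac12,\frac1{2r^2}\Big\} .
\]
Since $r\pa_r\Omega+2\Omega\in[0,1]$, the function $\Omega$ is $1$-Lipschitz in $\ln r$. In the symmetric setting, $\Omega=1/2$ for $r\le r_-$. We define the \emph{outer lag} and the \emph{mean lag} by
\[
q_+(t):=\frac12-\frac1{2r_+(t)^2},\qquad
\bar q(t):=\frac1\pi\int_{D_t}\Big(\frac12-\Omega(t,|x|)\Big)\dd x .
\]

\begin{proposition}[Transport of the twist]\label{Prop.twist}
Let $D_0$ be admissible and $m$-fold with $m\ge3$. Let $[d_-,d_+]$ be the range of $d(0,\cdot)$, and let $t\ge1$.
\begin{enumerate}[\rm(a)]
\item If $Z(t,s)$ is outermost, then $d(t,s)\le d_++\frac t2-\int_0^tq_+\dd\tau+\frac{Ct}m$.
\item If $Z(t,s)$ is innermost, then $d(t,s)\ge d_-+\frac t2-\frac{Ct}m$.
\item For every particle with $x(0)\in D_0\setminus\{0\}$, there is $s$ with $|Z(t,s)|\ge|x(t)|$ and
\[
d_--\frac{Ct}m\le d(t,s)-\int_0^t\Omega(\tau,|x(\tau)|)\dd\tau\le d_++\frac{Ct}m .
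\]
\end{enumerate}
\end{proposition}

\begin{proposition}[Bounds for the lags]\label{Prop.lag}
Let $D_0\ne\D$ be admissible and $m$-fold. There is an absolute constant $C_1$ such that, at every time,
\[
\kappa\le C_1\Big(q_++\bar q+\frac1m\Big),\qquad \bar q\le C_1I\ln(\e+1/I).
\]
\end{proposition}

Proposition \ref{Prop.twist} is proved in Section \ref{Sec.local}, and Proposition \ref{Prop.lag} in Section \ref{Sec.energy}.

\subsection{Proof of Theorem \ref{Thm1} and Corollary \ref{Cor}}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Put $N(t):=\osc_sd(t,s)$. By \eqref{osc}, $mN(t)\le2\pi+\cK(D_t)$. If $C_*\ge2C_1$, Proposition \ref{Prop.lag} gives $q_++\bar q\ge\kappa/(2C_1)$ at all times.

(i) Parts (a) and (b) of Proposition \ref{Prop.twist} give
\[
N(t)\ge\int_0^tq_+\dd\tau-N(0)-\frac{Ct}m .
\]
Parts (b) and (c), averaged over $x(0)\in D_0$, give the same bound with $\bar q$ in place of $q_+$. We add the two bounds and use $1/m\le\kappa/C_*$. For large $C_*$ this yields $N(t)\ge c\kappa t-N(0)$. Hence $\cK(D_t)\ge cm\kappa t-\cK(D_0)-4\pi$, which proves (i).

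(ii) Winding close to the origin costs little length, so we need two boundary points away from it. We now have $\bar q\le C_1\kappa/C_*$. For large $C_*$, it follows that $q_+-\frac43\bar q\ge\kappa/(4C_1)$.

Fix $t\ge1$. The particles of the patch with $|x(t)|\ge1/2$ fill an area of at least $3\pi/4$. Since $\frac12-\Omega\ge0$, one of them satisfies
\[
\int_0^t\Big(\frac12-\Omega(\tau,|x(\tau)|)\Big)\dd\tau\le\frac43\int_0^t\bar q\dd\tau .
\]
Let $s_1$ be the label given by part (c) for this particle, and let $s_2$ label an outermost point. By symmetry we may assume $|s_1-s_2|<p$. Both points lie in $\{|x|\ge1/2\}$, and for large $C_*$,
\begin{equation}\label{angle}
\vartheta(t,s_1;0)-\vartheta(t,s_2;0)\ge c\kappa t-N(0)-p .
\end{equation}

Let $\gamma$ be the boundary arc with labels between $s_1$ and $s_2$. We claim that the left side of \eqref{angle} is at most $\pi|\gamma|$. On $\gamma\cap\{|x|\ge1/2\}$ we have $|\mathrm d\theta|\le2|\mathrm dz|$. The rest of $\gamma$ consists of at most countably many excursions into $B_{1/2}$, with endpoints on $\pa B_{1/2}$.

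Let $\Delta$ be the change of angle along one excursion, and lift the excursion by $w=\ln z$. The lift lies in the half-plane $\operatorname{Re}w\le-\ln2$ and has its endpoints on the edge. Its translate by $\ii p$ is another piece of the lifted boundary, with a disjoint interval of labels, so the two do not meet. Their endpoints therefore cannot interlace, and $|\Delta|\le p\le\pi$. The excursion is at least as long as its chord, which has length $\sin(|\Delta|/2)\ge|\Delta|/\pi$. This proves the claim.

Since $|\pa D_t|\ge m|\gamma|$, we obtain $\pi|\pa D_t|\ge cm\kappa t-\cK(D_0)-4\pi$, and (ii) follows.
\end{proof}

For bounded sets $D,V$ and $g=\one_D-\one_V$, we have
\begin{equation}\label{Ediff}
E(D)-E(V)=-\int\psi_Vg\dd x+Q(g).
\end{equation}
Take $V=\D$ and $|D|=\pi$. Then $\psi_\D=\frac14(\sigma-1)$ in $\D$ and $\psi_\D=\frac14\ln\sigma$ outside. Hence
\begin{equation}\label{kappaI}
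I=\frac12\int|\sigma-1||g|\dd x,\qquad
\kappa I=\frac14\int_{D\setminus\D}(\sigma-1-\ln\sigma)\dd x+Q(g).
\end{equation}

\begin{proof}[Proof of Corollary \ref{Cor}]
For large $C_f$, the domain is admissible and $m\ge3$. By \eqref{kappaI} and $Q(g)\ge0$,
\[
I=\frac{\delta^2}8\int_0^{2\pi}f^2\dd\theta,\qquad \kappa I\ge c\,\delta^3\int_0^{2\pi}\max\{f,0\}^3\dd\theta .
\]
Thus $\kappa\ge c_f\delta$ with $c_f>0$. Both hypotheses of Theorem \ref{Thm1} hold when $m\delta$ is large and $\delta$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
We need one static and one dynamical statement. They are proved in Sections \ref{Sec.energy} and \ref{Sec.nosym}.

\begin{proposition}[Maximality of Kelvin waves]\label{Prop.max}
For each $m\ge2$ there is $\ell_m\in(0,1/2)$ such that the following holds for all small $a>0$. Let $D\subset B_{1+\ell_m}$ be admissible, and $m$-fold if $m\ge3$. If $I(D)=I(V_a)$ and $E(D)\ge E(V_a)$, then $D$ is a rotation of $V_a$.
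\end{proposition}

\begin{proposition}[Growth for a protruding patch]\label{Prop.fil}
For each $\ell\in(0,1)$ there is $I_\ell>0$ with the following property. If $D_0$ is admissible, $I(D_0)\le I_\ell$, and $r_+(t)\ge1+\ell$ for all $t\ge0$, then
\[
|\pa D_t|\ge\frac{\ell t}{20}-C\cK(D_0)\qquad\forall\ t\ge0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Choose $a_m$ so small that Proposition \ref{Prop.max} applies and $I(V_a)\le I_{\ell_m}$ for $a<a_m$. Suppose that $D_0$ is not a rotation of $V_a$. By uniqueness backward in time, no $D_t$ is a rotation of $V_a$. Since $I$ and $E$ are conserved, Proposition \ref{Prop.max} gives $r_+(t)\ge1+\ell_m$ for all $t$. Proposition \ref{Prop.fil} completes the proof, with $c_m=\ell_m/20$.
\end{proof}

\section{Properties of tethers}\label{Sec.tether}

Fix $t$ and $y\in D_t$. A \emph{tether} is a path $\gamma$ that starts at a boundary point $Z(t,s)$ and lies either in $\C\setminus D_t$ or in $\overline{D_t}\setminus\{y\}$. Continue $\arg(\cdot-y)$ along $\gamma$ from the initial value $\vartheta(t,s;y)$, and subtract $s$. We call the resulting function the \emph{index} along $\gamma$. Its range is an interval $J(\gamma)$, which contains $d(t,s;y)$.

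\begin{lemma}\label{Lem.tether}
Let $\gamma,\gamma'$ be tethers with ranges $J,J'$. Let $p=2\pi$, or $p=2\pi/m$ in the symmetric setting.
\begin{enumerate}[\rm(a)]
\item If both tend to $\infty$, or both tend to $y$, then $\inf J\le\sup J'+p$.
\item If both end at the same point of $D_t\setminus\{y\}$, then $\dist(J,J')\le|J|+|J'|+p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s,s'$ be the starting labels, and lift by $w=\ln(z-y)$. The boundary lifts to a simple curve parametrized by $s\in\R$. Translation by $\ii p$ preserves this curve and its two sides. It increases labels and angles by $p$, so it does not change indices.

(a) Suppose that $\inf J>\sup J'+p$. Translate $\gamma$ so that $s'-p\le s<s'$. Every angle on $\gamma$ is then at least $\inf J+s>\sup J'+s'$, and so exceeds every angle on $\gamma'$. In particular, the lifts are disjoint.

Take a circle centered at $y$, which encloses $\overline{D_t}$ in the first case and lies in $D_t$ in the second. Stop both tethers when they first reach it. By the Schoenflies theorem, the closed region between $\pa D_t$ and the circle is an annulus, and its lift is a strip. Two disjoint paths across a strip have their endpoints in the same order on both edges. Here $\gamma$ precedes $\gamma'$ on one edge and follows it on the other. This is a contradiction.

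(b) Change $s'$ by a multiple of $2\pi$ so that the lifts have the same endpoint. The two indices there differ by $|s-s'|$, so $\dist(J,J')\le|s-s'|$. The lifts together form a path between the boundary points labeled $s$ and $s'$. Its angles fill an interval of length $W\le|J|+|J'|$.

Let $n$ be the least integer with $np>W$. The path is disjoint from its translate by $\ii np$. Both lie in the lift of $\overline{D_t}\setminus\{y\}$, which is homeomorphic to a closed half-plane. Their endpoints therefore cannot interlace. Hence $|s-s'|\le np\le W+p$.
\end{proof}

Let $y(\tau)$ be a particle of the patch, and let $t_0<t_1$. The flow pulls a tether at time $t_1$, relative to $y(t_1)$, back to a tether at time $t_0$, relative to $y(t_0)$. The starting label is unchanged. A tether that tends to $\infty$, or to $y$, keeps this property. By uniqueness of continuous lifts, each particle $z(\tau)$ of the tether satisfies
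\begin{equation}\label{pull}
\text{index of }z(t_0)=\text{index of }z(t_1)-\int_{t_0}^{t_1}\operatorname{Im}\frac{u(\tau,z(\tau))-u(\tau,y(\tau))}{z(\tau)-y(\tau)}\dd\tau .
\end{equation}

\section{Localization of the Biot--Savart law}\label{Sec.local}

\subsection{The series expansion}
The next lemma is the decomposition of \cite{SWZ}, applied to a patch.

\begin{lemma}\label{Lem.local}
If $D_t$ is $m$-fold with $m\ge3$, then
\[
\Big|\frac{u(t,x)}x-\ii\,\Omega(t,|x|)\Big|\le\frac Cm\qquad\forall\ x\ne0 .
\]
\end{lemma}

\begin{proof}
We have $\overline{u(x)}=\frac1{2\pi\ii}\int_{D_t}\frac{\mathrm dy}{x-y}$. Averaging over the $m$ rotations of $y$ gives
\[
\overline{u(x)/x}=\frac1{2\pi\ii|x|^2}\int_{D_t}\frac{\mathrm dy}{1-(y/x)^m}
=-\ii\,\Omega(t,|x|)+\frac1{2\pi\ii|x|^2}\int_{D_t}k(y/x)\dd y .
\]
Here $k(w)=\sum_{n\ge1}w^{mn}$ for $|w|<1$, and $k(w)=-\sum_{n\ge1}w^{-mn}$ for $|w|>1$. Let $0<\rho<1$. By the Cauchy--Schwarz inequality and Parseval's identity, the mean of $|k|$ on either circle $|w|=\rho^{\pm1}$ is at most $\rho^m(1-\rho^{2m})^{-1/2}$. With $v=\rho^m$, the last term is therefore bounded by
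\[
\frac1{2\pi}\int_\C|k|\le\int_0^1\frac{\rho^{m+1}+\rho^{m-3}}{\sqrt{1-\rho^{2m}}}\dd\rho
\le\frac2m\int_0^1\frac{v^{-2/3}}{\sqrt{1-v^2}}\dd v .\qedhere
\]
\end{proof}

Thus every particle $z(\tau)\ne0$ satisfies
\begin{equation}\label{particle}
\frac{\mathrm d}{\mathrm d\tau}\ln|z|=O\Big(\frac1m\Big),\qquad
\frac{\mathrm d}{\mathrm d\tau}\arg z=\Omega(\tau,|z|)+O\Big(\frac1m\Big).
\end{equation}
In particular, $\ln r_\pm$ are Lipschitz in time with constant $C/m$.

\subsection{Proof of Proposition \ref{Prop.twist}}
We work in the symmetric setting. Divide $[0,t]$ into at most $t$ steps, each of length between $1$ and $2$. At each division time we choose a boundary point of a prescribed kind. Let $[t_0,t_1]$ be one step, and let $d_0,d_1$ be the twists of the points chosen at its ends. In each case it suffices to estimate $d_1-d_0$ with an error $C/m$ and to sum over the steps.

\smallskip
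(a) We choose outermost points. The outward radial ray from the point chosen at time $t_j$ is a tether with range $\{d_j\}$. By \eqref{particle}, a particle lying on the ray at time $t_1$ satisfies $|z(\tau)|\ge\e^{-C/m}r_+(\tau)$ throughout the step. Its angular velocity is therefore at most $\frac12-q_+(\tau)+C/m$. By \eqref{pull}, all indices of the pulled-back ray are at least $d_1-\int_{t_0}^{t_1}(\frac12-q_+)\dd\tau-C/m$. We compare it with the ray at time $t_0$ by Lemma \ref{Lem.tether}(a), and obtain
\[
d_1-d_0\le\int_{t_0}^{t_1}\Big(\frac12-q_+\Big)\dd\tau+\frac Cm .
\]

(b) We choose innermost points, and use the radial segments from them toward $0$. A particle lying on the segment at time $t_1$ satisfies $|z(\tau)|\le\e^{C/m}r_-(\tau)$. Since $\Omega$ is Lipschitz in $\ln r$, its angular velocity is at least $\frac12-C/m$. All indices of the pulled-back segment are at most $d_1-\frac12(t_1-t_0)+C/m$. Lemma \ref{Lem.tether}(a) gives
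\[
d_1-d_0\ge\frac{t_1-t_0}2-\frac Cm .
\]

(c) To a point $x\in D_\tau\setminus\{0\}$ we attach the following tether. Put $\hat r:=\max\{|x|,r_-(\tau)\}$. Move radially from $x$ to the circle of radius $\hat r$. Then move counterclockwise along this circle until $\pa D_\tau$ is first met. The circle meets $\pa D_\tau$ because $r_-\le\hat r\le r_+$, and by symmetry this happens within an angle $p$. The reversed path is a tether whose range has length at most $p$. We choose its starting point, which has modulus $\hat r\ge|x|$.

Let $z(\tau)$ be a particle lying on the tether attached to $x(t_1)$. The two functions
\[
\ln\max\{|z(\tau)|,r_-(\tau)\},\qquad \ln\max\{|x(\tau)|,r_-(\tau)\}
\]
agree at $t_1$ and are Lipschitz with constant $C/m$. Moreover, $\Omega(\tau,r)=\Omega(\tau,\max\{r,r_-(\tau)\})$. Hence $\Omega(\tau,|z(\tau)|)=\Omega(\tau,|x(\tau)|)+O(1/m)$ on the step. By \eqref{pull} and \eqref{particle}, all indices of the pulled-back tether equal
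\[
d_1-\int_{t_0}^{t_1}\Omega(\tau,|x(\tau)|)\dd\tau+O\Big(\frac1m\Big).
\]
This tether ends at $x(t_0)$. So does the tether attached to $x(t_0)$, whose indices equal $d_0+O(1/m)$. Lemma \ref{Lem.tether}(b) gives
\[
\Big|d_1-d_0-\int_{t_0}^{t_1}\Omega(\tau,|x(\tau)|)\dd\tau\Big|\le\frac Cm .
\]
This completes the proof. \qed

\section{Estimates of the energy}\label{Sec.energy}

\subsection{The quadratic form}
Let $g$ have compact support and $|g|\le1$. Put
\[
h(\theta):=\int_0^\infty g(r\e^{\ii\theta})\,r\dd r,\qquad h_*(\theta):=\int_0^\infty|g(r\e^{\ii\theta})|\,r\dd r .
\]
Write $h=\alpha_0+\sum_{n\ge1}(\alpha_n\cos n\theta+\beta_n\sin n\theta)$ and $P_n:=\frac\pi2(\alpha_n^2+\beta_n^2)$. Let $\|\cdot\|$ be the norm of $L^2(0,2\pi)$.

\begin{lemma}\label{Lem.Q}
The following statements hold.
\begin{enumerate}[\rm(a)]
\item Suppose that $(\sigma-\sigma_*(\theta))g\ge0$ for some function $\sigma_*>0$. Put $S:=\frac12\int|\sigma-\sigma_*||g|\dd x$. Then $\sum_{n\ge1}P_n\le S$ and $\|h_*\|^2\le4S$.
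\item If $g$ is $m$-fold, then
\[
Q(g)=-\frac1{4\pi}\iint\ln\max\{|x|,|y|\}\,g(x)g(y)\dd x\dd y+O\Big(\frac1m\Big)\|h_*\|^2 .
\]
\item If $g$ is supported in $\{|r-1|\le\ell\}$ with $\ell\le1/2$, then
\[
Q(g)=\sum_{n\ge1}\frac{P_n}{2n}+O(\ell)\|h_*\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $h_\pm:=\frac12\int g_\pm\dd\sigma$, where $g_\pm$ are the positive and negative parts of $g$. Each $g_\pm$ is at most $1$ and lives on one side of $\sigma_*$. Hence $\int|\sigma-\sigma_*|g_\pm\dd\sigma\ge2h_\pm^2$, and $S\ge\frac12(\|h_+\|^2+\|h_-\|^2)$. This is at least $\frac12\|h\|^2\ge\sum P_n$, and at least $\frac14\|h_*\|^2$.

(b) Write $x=r\e^{\ii\theta}$, $y=r'\e^{\ii\theta'}$ and $\varphi=\theta-\theta'$. Averaging over rotations replaces $\ln|x-y|$ by
\[
\frac1m\ln|x^m-y^m|=\ln\max\{r,r'\}+\frac1m\ln|1-v\e^{\ii m\varphi}|,
\]
where $v=(\min\{r,r'\}/\max\{r,r'\})^m$. We have $|\sin(m\varphi/2)|\le|1-v\e^{\ii m\varphi}|\le2$. The last term is thus bounded in absolute value by $\frac1m\ln(2/|\sin(m\varphi/2)|)$. This function of $\varphi$ has $L^1$ norm $C/m$, and Young's inequality gives the result.

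(c) Put $\chi:=|\e^{\ii\theta}-\e^{\ii\theta'}|$. Since $|x-y|^2=(r-r')^2+rr'\chi^2$, on the support we have
\[
\big|\ln|x-y|-\ln\chi\big|\le C\ell+\ln(1+C\ell^2/\chi^2).
\]
The right side is a function of $\varphi$ with $L^1$ norm $O(\ell)$. We apply Young's inequality again and use $-\ln\chi=\sum_{n\ge1}n^{-1}\cos n\varphi$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop.lag}}
Fix a time, write $D=D_t$ and $g=\one_D-\one_\D$, and define
\[
M(\sigma):=\min\{\sigma,1\}-\frac{|D\cap B_{\sqrt\sigma}|}\pi,\qquad b:=M(1)=\frac{|D\setminus\D|}\pi=\frac{|\D\setminus D|}\pi .
\]
The function $M$ is nonnegative and $1$-Lipschitz, with $M(0)=0$. It is nondecreasing on $[0,1]$ and nonincreasing on $[1,\infty)$. By Fubini's theorem, $I=\frac\pi2\int_0^\infty M\dd\sigma$. These facts give
\begin{equation}\label{Mfacts}
\begin{gathered}
b^2\le\frac{2I}\pi,\qquad b\le\min\{1,r_+^2-1\}\le4q_+,\\
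M(\sigma)\le\min\Big\{\sigma,\frac{4I}\pi\Big\}\quad\text{for }\sigma\le\frac12 .
\end{gathered}
\end{equation}

Since $\int_{B_{\sqrt\sigma}}g=-\pi M(\sigma)$ and $\int g=0$, the main term in Lemma \ref{Lem.Q}(b) equals $\frac\pi8\int_0^\infty M^2\sigma^{-1}\dd\sigma$. Lemma \ref{Lem.Q}(a) with $\sigma_*=1$ gives $\|h_*\|^2\le4I$. Hence \eqref{kappaI} becomes
\begin{equation}\label{kappaM}
\kappa I=\frac\pi4\int_1^\infty\Big(1-\frac1\sigma\Big)M\dd\sigma+\frac\pi8\int_0^\infty\frac{M^2}\sigma\dd\sigma+O\Big(\frac Im\Big).
\end{equation}
The first term is at most $q_+I$, because $M=0$ for $\sigma\ge r_+^2$. In the second term, the range $\sigma\ge1/2$ contributes at most $CbI\le Cq_+I$. By \eqref{Mfacts}, the range $\sigma\le1/2$ contributes at most $CI\int_0^1M\sigma^{-1}\dd\sigma$. In $\D$ we have $\frac12-\Omega=M/(2\sigma)$, so
\[
\frac12\int_0^1\frac M\sigma\dd\sigma=\frac1\pi\int_\D\Big(\frac12-\Omega\Big)\dd x\le\bar q+\frac b2\le\bar q+2q_+ .
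\]
This proves the first inequality of the proposition.

Outside $\D$ we have $\frac12-\Omega=\frac{\sigma-1+M}{2\sigma}\le\frac12(\sigma-1+b)$. Therefore, by \eqref{kappaI} and \eqref{Mfacts},
\[
\bar q\le\frac12\int_0^1\frac M\sigma\dd\sigma+\frac I\pi+\frac{b^2}2\lesssim I\ln(\e+1/I).
\]
This proves the second inequality. \qed

\smallskip
The remainder in \eqref{kappaM} is the kinetic energy of the nonradial part of $g$, so it is nonnegative. By the Cauchy--Schwarz inequality, it follows that $\int_0^2M\lesssim(\kappa I)^{1/2}$. Also $\int_2^\infty M\lesssim\kappa I$. Hence
\begin{equation}\label{kappa-low}
\kappa\gtrsim\min\{I,1\},
\end{equation}
as stated in the introduction.

\subsection{Proof of Proposition \ref{Prop.max}}
Fix $m$, and let $\ell\in(0,1/2)$ be chosen below. Here $o(1)$ denotes a quantity that tends to $0$ as $a\to0$, for fixed $m$ and $\ell$, uniformly in $D\subset B_{1+\ell}$. Write $V=V_a$. Rotate $D$ so that
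\begin{equation}\label{phase}
\int_{D\setminus B_{1-\ell}}\e^{\ii m\theta}\dd x\in[0,\infty).
\end{equation}
Put $g=\one_D-\one_V$ and $S=\frac12\int|\sigma-\sigma_a(\theta)||g|\dd x$. Note that $(\sigma-\sigma_a)g\ge0$. We shall prove that $S=0$.

Split $g=g_1+g_2$, where $g_2=g\one_{B_{1-\ell}}$. The first bound in \eqref{Mfacts} needs no symmetry. Applied to $D$ and $V$, it gives $\|g\|_{L^1}\lesssim a$, and hence $S\lesssim a$. By Lemma \ref{Lem.Q}(a) and the definition of $S$, for small $a$,
\begin{equation}\label{g12}
\|g\|_{L^1}\lesssim\sqrt S,\qquad\|g_2\|_{L^1}\lesssim S/\ell=o(1)\sqrt S .
\end{equation}
Below, $\alpha_n,\beta_n,P_n$ refer to $g_1$. By Lemma \ref{Lem.Q}(a), $\sum P_n\le S$.

\smallskip\noindent\textbf{Step 1. A lower bound for $Q(g)$.}
Let $\Psi=\psi_V-\lambda_a|x|^2/2-\mathrm{const}$, with the constant chosen so that $\Psi=0$ on $\pa V$. Let $\Psi_0=\psi_\D-\frac{m-1}{4m}|x|^2$. Then $\pa_\sigma\Psi_0\ge\frac1{4m}-\ell$ in $B_{1+\ell}$. By \eqref{Kelvin}, $\nabla(\Psi-\Psi_0)=o(1)$ uniformly in $B_2$. We integrate along rays from $\pa V$ and use $|r-\sqrt{\sigma_a}|\le2|\sigma-\sigma_a|$. This gives
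\[
\Psi g\ge\Big(\frac1{4m}-\ell-o(1)\Big)|\sigma-\sigma_a||g| .
\]
Since $\int g=\int|x|^2g=0$, identity \eqref{Ediff} and $E(D)\ge E(V)$ imply
\begin{equation}\label{Qlow}
Q(g)\ge\int\Psi g\dd x\ge\Big(\frac1{2m}-2\ell-o(1)\Big)S .
\end{equation}

\noindent\textbf{Step 2. The $m$-th mode dominates.}
The logarithm is locally square integrable, so
\[
|Q(g)-Q(g_1)|\lesssim\|g_2\|_{L^1}\|g\|_{L^2}=o(1)S .
\]
If $m\ge3$, then $P_n=0$ for $1\le n<m$ by symmetry. If $m=2$, we use $\int xg\dd x=0$ and \eqref{g12} to get
\[
\Big|\int g_1\e^{\ii\theta}\dd x\Big|=\Big|\int g_1(\e^{\ii\theta}-x)\dd x-\int g_2\,x\dd x\Big|\le(C\ell+o(1))\sqrt S .
\]
Thus $P_1\le(C\ell+o(1))S$. In both cases, Lemma \ref{Lem.Q}(c) yields
\[
Q(g)\le\frac{P_m}{2m}+\frac{S-P_m}{2(m+1)}+(C\ell+o(1))S .
\]
Together with \eqref{Qlow}, this gives $S-P_m\le2m(m+1)(C\ell+o(1))S$. We fix $\ell=\ell_m$ so small that the right side is at most $S/4$ for small $a$. Then $S\le\frac43P_m$.

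\smallskip\noindent\textbf{Step 3. The impulse constraint.}
Since $\sigma_a$ is even, the integral in \eqref{phase} with $V$ in place of $D$ is real. By \eqref{Kelvin} it equals $\pi a+o(a)$. Subtracting it from \eqref{phase}, we find $\beta_m=0$ and $\alpha_m\ge-a-o(a)$. In particular,
\begin{equation}\label{Sup}
S\le\frac{2\pi}3\alpha_m^2 .
\end{equation}
By \eqref{Kelvin} and \eqref{g12}, the equality of the areas and impulses gives
\[
0=\frac12\int(\sigma-1)g\dd x=S+\frac12\int(\sigma_a-1)g\dd x=S+\pi a\alpha_m+o(a)\sqrt S .
\]
Suppose that $S>0$. By \eqref{Sup}, $\alpha_m\ne0$ and $S=-\pi a\alpha_m+o(a)|\alpha_m|$. Hence $\alpha_m<0$ and $S\ge(\pi-o(1))a|\alpha_m|$. On the other hand, we now have $|\alpha_m|\le a+o(a)$, so \eqref{Sup} gives $S\le(\frac{2\pi}3+o(1))a|\alpha_m|$. These bounds are incompatible for small $a$. Therefore $S=0$ and $D=V$. \qed

\begin{remark}\label{Rem}
Apply \eqref{kappaI} and Lemma \ref{Lem.Q}(c) to $g=\one_{V_a}-\one_\D$, with $\ell=O(a)$. This gives $\kappa(V_a)\to1/(2m)$ as $a\to0$.

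There are patches above the threshold with arbitrarily small impulse. Place $m\ge2$ discs of total area $\eta$ symmetrically on the circle $|x|=3$. Join them to a central disc by corridors of area $o(\eta)$, so as to obtain an admissible $m$-fold domain. As $\eta\to0$, \eqref{kappaI} gives $I=4\eta+o(\eta)$ and
\[
\kappa\ge\frac{8-\ln9}{16}-o(1)>\frac13 .
\]
At equal impulse, a larger $\kappa$ means a larger energy. So these domains satisfy the strict inequality in Theorem \ref{Thm2}. For $m=2$, so do all nearby admissible domains.
\end{remark}

\section{Proof of Proposition \ref{Prop.fil}}\label{Sec.nosym}

No symmetry is assumed in this section, and $p=2\pi$. Write $u=u_\D+u'$. The Rankine velocity $u_\D$ equals $\ii x/2$ in $\D$ and $\ii x/(2|x|^2)$ outside. The field $u'$ has vorticity $g=\one_{D_t}-\one_\D$. We use the first bound in \eqref{Mfacts}, the estimate $\|u'\|_{L^\infty}\lesssim\|g\|_{L^1}^{1/2}\|g\|_{L^\infty}^{1/2}$, and the Calder\'on--Zygmund inequality. With $\eps:=CI^{1/4}$, they give at all times
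\begin{equation}\label{small}
\|g\|_{L^1}\le\eps^2,\qquad\|u'\|_{L^\infty}\le\eps,\qquad\|\nabla u'\|_{L^4}\lesssim\eps^{1/2}.
\end{equation}
In particular, the radial speed of every particle is at most $\eps$.

Put $T:=100\pi/\ell$ and $\rho:=(4T\eps)^{1/2}$. We take $I_\ell$ so small that $\rho\le c\ell$, where $c$ is a small absolute constant. For $t<T$ the assertion is trivial, since $\ell t/20\le5\pi$. For $t\ge T$ we divide $[0,t]$ into steps of length between $T$ and $2T$. As before, $[t_0,t_1]$ denotes one step.

\subsection{The outermost point}
Let $Z=Z(\tau,s)$ be outermost. Every $y\in D_\tau$ has $|y|<|Z|$. The number
\[
A:=d(\tau,s;y)-\Arg(1-y/Z)
\]
is continuous in $y$ and belongs to $\arg Z-s+2\pi\Z$. It is therefore independent of $y$. On the outward radial ray from $Z$, the index at $z$ is $A+\Arg(1-y/z)$, which is within $\pi/2$ of $A$. Choose an outermost point at each division time, and let $A_0,A_1$ be the values at the ends of the step.

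By \eqref{small}, some particle of the patch has $|y(t_0)|<1/2$. It stays in $\D$ during the step. A particle $z$ lying on the ray at time $t_1$ has $|z|\ge1+\ell-2T\eps\ge1+\ell/2$ during the step. Hence
\[
\frac{\mathrm d}{\mathrm d\tau}\arg z\le\frac1{2(1+\ell/2)^2}+\eps\le\frac12-\frac\ell4+\eps .
\]
Since $|y|<|z|$ throughout the step, $\Arg(1-y/z)$ is continuous in time. By \eqref{pull}, the index of $z(t_0)$ on the pulled-back ray is
\[
A_1-\int_{t_0}^{t_1}\frac{\mathrm d}{\mathrm d\tau}\arg z\dd\tau+\Arg\Big(1-\frac{y(t_0)}{z(t_0)}\Big).
\]
We compare with the ray at time $t_0$ by Lemma \ref{Lem.tether}(a), and obtain
\begin{equation}\label{outer}
A_1-A_0\le\Big(\frac12-\frac\ell4+\eps\Big)(t_1-t_0)+3\pi .
\end{equation}

\subsection{The point nearest to a particle}
Now let $y(\tau)$ be any particle of the patch. At each division time choose a boundary point nearest to $y$. Let $d_0,d_1$ be the twists, relative to $y$, of the points chosen at $t_0,t_1$. The segment from such a point toward $y(t_j)$ is a tether with range $\{d_j\}$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and define
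\[
G(\tau,y):=\rho+\one_{\{|y|>1-\rho\}}+C\big(\mathcal M(|\nabla u'(\tau)|^3)(y)\big)^{1/3}.
\]
We claim that every particle $z$ lying on the segment at time $t_1$ satisfies
\begin{equation}\label{rot}
\Big|\frac{u(\tau,z(\tau))-u(\tau,y(\tau))}{z(\tau)-y(\tau)}-\frac\ii2\Big|\le G(\tau,y(\tau))\qquad\forall\ \tau\in[t_0,t_1].
\end{equation}

The contribution of $u'$ is bounded by the last term of $G$. This is Morrey's inequality on the disc with center $y$ and radius $|z-y|$. It remains to consider $v:=u_\D-\ii x/2$. This field is $1$-Lipschitz and vanishes in $\D$, which settles the case $|y(\tau)|>1-\rho$.

Suppose that $|y(\tau)|\le1-\rho$. Then $|y(t_1)|\le1$. Consider the largest open disc in $D_{t_1}$ centered at $y(t_1)$. The segment is one of its radii. If this disc reaches $|x|=1+\zeta$ with $\zeta>0$, it contains a disc of diameter $\zeta$ outside $\D$. By \eqref{small}, $\zeta\le2\eps$. Hence $|z(\tau)|\le1+2\eps+2T\eps\le1+\rho^2$. If $|z(\tau)|\le1$, then $v$ contributes nothing. Otherwise $|v(z)|\le\rho^2$, $v(y)=0$ and $|z-y|\ge\rho$. This proves \eqref{rot}.

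By \eqref{pull}, \eqref{rot} and Lemma \ref{Lem.tether}(a),
\begin{equation}\label{inner}
d_1-d_0\ge\frac{t_1-t_0}2-\int_{t_0}^{t_1}G(\tau,y(\tau))\dd\tau-2\pi .
\end{equation}

\subsection{Averaging over the patch}
We subtract \eqref{outer} from \eqref{inner} and sum over the steps. There are at most $t/T$ of them, and $5\pi/T=\ell/20$. At time $0$ the oscillation of the twist is at most $2\pi+\cK(D_0)$, by \eqref{osc}. At time $t$ we use the first inequality of \eqref{osc}. For every particle $y$ of the patch, we get
\[
\oint_{\pa D_t}\frac{|\mathrm dz|}{|z-y(t)|}\ge\Big(\frac\ell5-\eps\Big)t-\int_0^tG(\tau,y(\tau))\dd\tau-C\cK(D_0).
\]
We integrate over $y(0)\in D_0$ and use that the flow preserves area. Since $|D_t|=\pi$, we have $\int_{D_t}|z-y|^{-1}\dd y\le2\pi$ for every $z$. By H\"older's inequality, the maximal theorem in $L^{4/3}$, and \eqref{small},
\[
\int_{D_\tau}G(\tau,y)\dd y\lesssim\rho+\eps^2+\|\nabla u'(\tau)\|_{L^4}\lesssim\rho .
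\]
Therefore
\[
2\pi|\pa D_t|\ge\Big(\frac{\pi\ell}5-C\rho\Big)t-C\cK(D_0).
\]
Since $\rho\le c\ell$ with $c$ small, the proposition follows. \qed

\end{document}
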